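\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\tHam}{\widetilde{\mathit{Ham}}}
\newcommand{\Symp}{\mathit{Symp}}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Symplectic Quasi-States on the Four-Torus\\ and Anti-Periodic Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
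\maketitle

\begin{abstract}
We construct non-linear symplectic quasi-states on the four-torus with
any linear symplectic form, answering a question of Entov and
Polterovich. The construction also covers aspherical locally symmetric
K\"ahler surfaces and aspherical symplectic surface bundles over a base
of genus at least two. In place of quantum homology it uses
anti-periodic Hamiltonian orbits in the universal cover. We also show
that a torus whose linear symplectic form is not proportional to an
integral one has no Calabi quasi-morphism.
\end{abstract}

\section{Quasi-states and quasi-morphisms on aspherical manifolds}
\label{sec-intro}

\noindent{\sc Symplectic quasi-states:} Throughout the paper
$(M,\omega)$ is a closed connected symplectic manifold of dimension
$2n$. Following \cite{EP-toric}, we call $\zeta: C(M)\to\R$ a
{\it symplectic quasi-state} if it obeys three axioms.

\medskip
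\noindent{\bf Quasi-linearity:} $\zeta$ is linear on the span of any two
Poisson commuting smooth functions.

\smallskip
\noindent{\bf Monotonicity:} $F\leq G$ implies $\zeta(F)\leq\zeta(G)$.

\smallskip
\noindent{\bf Normalization:} $\zeta(1)=1$.

\medskip
A subset of $M$ is {\it displaceable} if some element of the Hamiltonian
group $\Ham(M)$ moves it off its closure. We say that $\zeta$ has the
{\it vanishing property} if it is zero on all functions with
displaceable support. A partition of unity shows that such a $\zeta$
cannot be linear. It has the {\it invariance property} if it is
preserved by the identity component $\Symp_0(M)$ of the
symplectomorphism group. It is {\it dispersion-free} if
$\zeta(F^2)=\zeta(F)^2$ for all $F$.

\medskip
\noindent{\sc Calabi quasi-morphisms:} Write $\phi_H$ for the element of
the universal cover $\tHam(M)$ generated by a Hamiltonian $H_t$,
$0\le t\le 1$. A {\it Calabi quasi-morphism} \cite{EP-qmm} is a function
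$\mu:\tHam(M)\to\R$ such that the {\it defect}
$\sup|\mu(\phi\psi)-\mu(\phi)-\mu(\psi)|$ is finite,
$\mu(\phi^k)=k\mu(\phi)$ for $k\in\Z$, and
\[
\mu(\phi_H)=\int_0^1dt\int_M H_t\,\omega^n
\]
whenever all $H_t$ are supported in one displaceable open set.

\medskip
\noindent{\sc Earlier work:} Entov and Polterovich
\cite[Theorem 1.1]{EP-toric} proved that a toric Fano $4$-manifold with a
rational symplectic form carries both a Calabi quasi-morphism and a
symplectic quasi-state with the vanishing and the invariance properties.
By an observation of McDuff reported there, a field summand in quantum
homology is enough for this. The toric Fano case was studied further in
\cite{OT}. Using deformed quantum homology, Usher \cite{Usher} reached
all closed toric manifolds and point blow-ups; see also \cite{FOOO}.
Borman \cite{Borman} obtained further examples by symplectic reduction.
We refer to \cite{Entov} for a survey.

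These methods give nothing when $\pi_2(M)=0$, because the quantum
product is then the classical one. Surfaces can be treated by other
means \cite{Aar,EP-qst,Py1,Py2}, and there is a related theory on the open
manifold $T^*\T^n$ \cite{Vit-hom}. In dimension at least four, Dickstein
and Zapolsky \cite{DZ} showed that a soft construction due to Aarnes
yields no non-linear symplectic quasi-states. Entov and Polterovich
asked in \cite[Section 1]{EP-toric} whether the standard $\T^4$ has a
non-linear symplectic quasi-state. Dickstein \cite{Dick} records this as
open in November 2026, together with the question of whether any
symplectically aspherical closed manifold of dimension greater than two
has one.

\medskip
\noindent{\sc Results:} We answer both questions in the affirmative.
Denote by $\HH$ the hyperbolic plane, with any constant negative
curvature.

\begin{thm}\label{thm-main}
Let $(M,\omega)$ be a closed symplectic $4$-manifold of one of the
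following types:
\begin{itemize}
\item[(A)] $\T^4=\R^4/\Z^4$ with a linear (constant coefficient)
symplectic form;
\item[(B)] a K\"ahler surface whose universal cover is, as a K\"ahler
manifold, $\C^2$, $\HH\times\C$, $\HH\times\HH$ or the complex hyperbolic
plane;
\item[(C)] a smooth fiber bundle over a closed orientable surface of
genus $\geq 2$, whose fibers are connected symplectic surfaces of genus
$\geq 1$.
\end{itemize}
Then $M$ admits a symplectic quasi-state with the vanishing and the
invariance properties. It also admits a dispersion-free
$\Ham(M)$-invariant symplectic quasi-state with the vanishing property.
\end{thm}

On $\T^4$ we get a different dispersion-free quasi-state for every point
of the torus (Remark~\ref{rem-points}). One would like the whole
conclusion of \cite[Theorem 1.1]{EP-toric} to hold on every closed
symplectic manifold. Its quasi-morphism half, however, is false in every
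dimension $\geq 4$.

\begin{thm}\label{thm-no-qm}
Let $\omega$ be a linear symplectic form on $\T^{2n}=\R^{2n}/\Z^{2n}$
which is not a real multiple of an integral form. Then
$(\T^{2n},\omega)$ admits no Calabi quasi-morphism.
\end{thm}

No continuity of the quasi-morphism is assumed here. The proof uses
circle-valued functions with incommensurable constant Poisson brackets.
Dickstein \cite{Dick} used such functions to rule out quasi-states with
the vanishing property that satisfy the Poisson bracket inequality of
\cite{EPZ}. Together the two theorems give four-tori which carry a
quasi-state with the vanishing and the invariance properties but no
Calabi quasi-morphism.

We do not decide whether every closed symplectic manifold has a
non-linear symplectic quasi-state. In particular $\T^{2n}$, $n\geq3$,
remains open, as does the existence of a Calabi quasi-morphism on the
standard $\T^4$.

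\medskip
\noindent{\sc The method:} We identify the universal cover of $M$ with
the standard $\R^4$ and study Hamiltonian trajectories with
$z(1)=-z(0)$. This variational problem has one-dimensional homology, so
its only spectral number $c$ is odd: $c(-F)=-c(F)$
(Section~\ref{sec-spectral}). Oddness takes over the role of the field
summand. We have no triangle inequality for $c$ and do not homogenize
it. Instead we use it to decide which compact subsets of $M$ are large,
and obtain $\zeta$ from the large sets (Section~\ref{sec-fromto}).
Dimension four enters only in the proof of quasi-linearity, through the
fact that regular common level sets of two commuting functions consist
of Lagrangian tori (Section~\ref{sec-four}). Theorem~\ref{thm-no-qm} is
proved in Section~\ref{sec-no-qm}.

\section{Anti-periodic orbits}\label{sec-spectral}

\noindent{\sc The setting:} Let $\omega$ be a linear symplectic form on
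$\R^{2n}$, with primitive $\lambda_z=\frac12\omega(z,\cdot)$. The
Hamiltonian vector field is defined by $\omega(\cdot,\sgrad H)=dH$, and
its flow is $\phi^t_H$. Fix a complete $\omega$-compatible Riemannian
metric $g$ on $\R^{2n}$ such that
\begin{equation}\label{eq-proper}
\dist_g(z,-z)\to\infty\quad\text{as}\quad z\to\infty .
\end{equation}
Let $\cH$ be the space of smooth functions $H$ on $[0,1]\times\R^{2n}$
for which $|H|+|dH_t|_g$ is bounded. A {\it family} $H^y$ in $\cH$ is
parametrized by a compact interval, is smooth in all variables, and
satisfies this bound uniformly in $y$. An {\it anti-periodic orbit} of
$H$ is a trajectory $z:[0,1]\to\R^{2n}$ with $z(1)=-z(0)$. Its
{\it action} is $\int_0^1(H_t(z)-\lambda(\dot z))\,dt$.

If $|dH_t|_g\leq s$, anti-periodic orbits have length at most $s$. By
\eqref{eq-proper} and completeness, they all lie in a compact set
$\Omega_s$ which depends only on $s$.

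\begin{prop}\label{prop-c}
There is a function $c:\cH\to\R$ with the following properties.

\smallskip
\noindent (A) The set $\cO(H)$ of anti-periodic orbits of action $c(H)$
is non-empty. For every family, $y\mapsto c(H^y)$ is Lipschitz. Its
derivative, where it exists, lies between the minimum and the maximum of
\[
\int_0^1\partial_yH^y_t(z(t))\,dt,\qquad z\in\cO(H^y).
\]

\noindent (B) $c(-F)=-c(F)$ for time-independent $F$.

\smallskip
\noindent (C) If $F,G\geq0$ are time-independent and have disjoint
supports, then $c(F+G)\leq\max(c(F),c(G))$.
\end{prop}

Applying (A) to a linear family gives
\begin{equation}\label{eq-mono}
\inf(H-H')\leq c(H)-c(H')\leq\sup(H-H').
\end{equation}

The construction of $c$ combines Viterbo's minimax \cite{Vit} with
Chaperon's broken trajectories \cite{Chap}, written in terms of midpoint
generating functions (cf.\ \cite{RO}). Part (C) is a relative of the max
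formulas for periodic orbits \cite{HLS,GT} and of the Mayer--Vietoris
property of Varolgunes \cite{Var}. We need it for arbitrary supports and
prove it directly.

\medskip
\noindent{\sc Finite-dimensional minimax:} Let $S=Q+B$ be a function on a
Euclidean space $E$, where $Q$ is a non-degenerate quadratic form and $B$
is bounded together with all its derivatives. Put $E^-=\{Q<-L\}$ with
$L>2\sup|B|$. The homology $H_*(E,E^-;\Z_2)$ is one-dimensional. Call a
relative cycle {\it essential} if it represents the generator, and set
\[
c(S)=\inf\{\max_\alpha S\ :\ \alpha\text{ is essential}\}.
\]
This number is independent of $L$, monotone in $B$ and $1$-Lipschitz in
the uniform norm, and $c(Q)=0$. In a family $S_y=Q+B_y$ we require all
derivatives of $B_y$, including those in $y$, to be bounded.

\begin{lemma}\label{lem-variation}
The number $c(S)$ is a critical value of $S$. The derivative of
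$c(S_y)$, where it exists, lies between the minimum and the maximum of
$\partial_yS_y$ over the critical points of $S_y$ at the level $c(S_y)$.
\end{lemma}

\begin{proof}
We work at $y=0$ and write $S=S_0$, $\dot S=\partial_yS_y|_{y=0}$ and
$\psi=|\nabla S|^2/(1+|\nabla S|^2)$. Suppose that $\dot S<b$ at all
critical points at the level $c(S)$. Since $\nabla S$ is proper, there is
$\epsilon>0$ such that $\dot S<b$ wherever $|S-c(S)|\leq\epsilon$ and
$\psi\leq\epsilon$. So for large $R$ we have $\dot S-R\psi\leq b$ on
$\{|S-c(S)|\leq\epsilon\}$. The flow $\varphi^y$ of
$-R\nabla S/(1+|\nabla S|^2)$ satisfies, uniformly on $E$,
\[
S_y\circ\varphi^y=S+y(\dot S-R\psi)+O(y^2).
\]
For small $y>0$ take an essential cycle with boundary in $\{Q<-2L\}$ on
which $S\leq c(S)+y^2$. Its image under $\varphi^y$ is essential, since
$S$ does not increase along the flow. Hence
$c(S_y)\leq c(S)+by+O(y^2)$.

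This gives the upper bound on the derivative, and reversing $y$ gives
the lower one. If $c(S)$ were a regular value, the constant family and
$b=-1$ would give a contradiction.
\end{proof}

We also use two classical identities \cite{Vit}, in which $Q'$ is a
non-degenerate quadratic form in additional variables:
\begin{equation}\label{eq-duality}
c(-S)=-c(S),\qquad c(S\oplus Q')=c(S).
\end{equation}
They are usually stated for compactly supported $B$. To reduce to that
case, multiply $B$ by a slowly varying cut-off function equal to $1$ on a
large ball. Along the linear homotopy all critical points stay in this
ball, so $c$ is unchanged by Lemma~\ref{lem-variation}.

\bigskip
\noindent{\sc Proof of Proposition~\ref{prop-c}.} Until the last step all
Hamiltonians are compactly supported, uniformly in the parameters.

\medskip
\noindent{\sc Discretizing the action:} Take a partition
$0=t_0\leq\dots\leq t_N=1$ with $N$ {\it even}. Let $\phi_j$ be the flow
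map of $H$ from time $t_{j-1}$ to time $t_j$, and write $z'=\phi_j(z)$.
If the mesh is small, $z\mapsto m=(z+z')/2$ is a diffeomorphism of
$\R^{2n}$. Define a compactly supported function by
\[
w_j(m)=\int_{t_{j-1}}^{t_j}\big(H_t-\lambda(\dot z)\big)\,dt
+\tfrac12\,\omega(z,z'),
\]
the integral being taken along the trajectory from $z$ to $z'$. The first
variation of this integral is
$\lambda_z(\delta z)-\lambda_{z'}(\delta z')+\int\delta H_t\,dt$. Adding
the variation of $\frac12\omega(z,z')$ turns the boundary terms into
$\omega(z-z',\delta m)$. Therefore
\begin{equation}\label{eq-w}
dw_j(m)=\omega(z-z',\cdot),\qquad
\partial_yw_j(m)=\int_{t_{j-1}}^{t_j}\partial_yH^y_t\,dt .
\end{equation}

Let $E$ be the space of sequences $(z_0,\dots,z_N)$ with $z_N=-z_0$. The
midpoints $m_j=(z_{j-1}+z_j)/2$ are linear coordinates on $E$: if they
all vanish, then $z_N=(-1)^Nz_0=z_0$, so the sequence is zero. Put
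\[
S_H=Q+\sum_{j=1}^Nw_j(m_j),\qquad
Q=-\frac12\sum_{j=1}^N\omega(z_{j-1},z_j).
\]
Using $z_N=-z_0$ we compute
\begin{equation}\label{eq-dS}
\partial S_H/\partial m_j=dw_j(m_j)-\omega(z_{j-1}-z_j,\cdot).
\end{equation}
By \eqref{eq-w}, this vanishes exactly when $z_j=\phi_j(z_{j-1})$. So the
critical points of $S_H$ are the anti-periodic orbits, and the critical
values are their actions. For $H=0$ the only critical point is $0$, hence
$Q$ is non-degenerate. We define $c(H)=c(S_H)$.

Let us check that the partition does not matter. For fixed $N$, the
partitions of small mesh form a convex set. On this set $c(S_H)$ is
continuous and takes values in the set of actions, which has measure zero
by Sard's theorem. So it is constant. Next, append two steps of zero
length. The new function is a quadratic polynomial in
$(m_{N+1},m_{N+2})$. By \eqref{eq-dS} it has exactly one critical point in
these variables, given by $z_N=z_{N+1}=z_{N+2}$, and there it equals the
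old function $S_H$. Completing the square turns it into $S_H\oplus Q'$,
and \eqref{eq-duality} applies.

Part (A) now follows from Lemma~\ref{lem-variation} and \eqref{eq-w}. For
(B) take the uniform partition. Replacing $F$ by $-F$ reverses the
trajectories and changes the sign of $w_j$. Thus
$S_{-F}(z_0,\dots,z_N)=-S_F(z_N,\dots,z_0)$, and (B) follows from
\eqref{eq-duality}.

\medskip
\noindent{\sc Disjoint supports:} Use one partition for all the
Hamiltonians $aF+bG$, $a,b\in[0,1]$. By \eqref{eq-w}, $S_{aF+bG}$ is
pointwise non-decreasing in $a$ and $b$. Choose a smooth
$\theta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Choose a smooth $\kappa\geq0$ with $\kappa(u)=0$ for
$|u|\leq2$ and $\kappa(u)=u^2$ for $|u|\geq3$. On $E\times\R$ consider
the family
\[
\widehat S_y(\xi,u)=S_{\theta(y-u)F+\theta(y+u)G}(\xi)-\kappa(u),
\qquad 0\leq y\leq1,
\]
whose quadratic part is $Q-u^2$. We claim that
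\begin{equation}\label{eq-chain}
c(F+G)\leq c(\widehat S_1)=c(\widehat S_0)\leq\max(c(F),c(G)).
\end{equation}

The restriction of $\widehat S_1$ to $\{u=0\}$ is $S_{F+G}$. An essential
cycle for $-Q$ in $E\times\{0\}$ is essential for $-Q+u^2$. Hence
$c(-\widehat S_1)\leq c(-S_{F+G})$, which by \eqref{eq-duality} is the
first inequality.

At a critical point $(\xi,u)$ of $\widehat S_y$, the sequence $\xi$ comes
from an orbit along which $F$ and $G$ have constant values $F_0$ and
$G_0$, with $F_0G_0=0$. There
\begin{align*}
\partial_y\widehat S_y&=\theta'(y-u)F_0+\theta'(y+u)G_0,\\
0=\partial_u\widehat S_y&=-\theta'(y-u)F_0+\theta'(y+u)G_0-\kappa'(u).
\end{align*}
If $|u|>2$, both values of $\theta'$ vanish. If $|u|\leq2$, the two terms
of $\partial_y\widehat S_y$ are equal and one of them is zero. In both
cases $\partial_y\widehat S_y=0$, so Lemma~\ref{lem-variation} gives the
equality in \eqref{eq-chain}.

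Finally let $a>\max(c(F),c(G))$. Since $S_F,S_G\geq Q$, we have $a>0$.
Take essential cycles $\alpha\subset\{S_F<a\}$ and
$\beta\subset\{S_G<a\}$. Both lie in $\{Q<a\}$. This set is contractible,
so $H_*(\{Q<a\},E^-)\cong H_*(E,E^-)$, and there is a chain
$\Delta\subset\{Q<a\}$ with $\partial\Delta=\alpha+\beta$ modulo $E^-$.
For large $T$, the chain
\[
\alpha\times[-T,0]+\Delta\times\{0\}+\beta\times[0,T]
\]
differs from $\alpha\times[-T,T]$ by $\partial(\Delta\times[0,T])$ modulo
$\{Q-u^2<-L\}$, so it is an essential cycle. We have
$\widehat S_0\leq S_F$ for $u\leq0$, $\widehat S_0=Q$ for $u=0$, and
$\widehat S_0\leq S_G$ for $u\geq0$. Thus $\widehat S_0<a$ on this cycle.
This proves \eqref{eq-chain} and (C).

\medskip
\noindent{\sc The end of the proof:} Let $H\in\cH$ satisfy
$|H|+|dH_t|_g\leq s$. Consider compactly supported smooth functions
$\chi:\R^{2n}\to[0,1]$ with $|d\chi|_g\leq1$ and $\chi=1$ near
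$\Omega_s$. They exist because $g$ is complete, and they form a convex
set. Since $|d(\chi H_t)|_g\leq s$, the anti-periodic orbits of $\chi H$
lie in $\Omega_s$ and coincide with those of $H$. By (A), $c(\chi H)$ is
independent of $\chi$, and we call it $c(H)$. A single $\chi$ serves a
whole family, so (A), (B) and (C) carry over to $\cH$.\qed

\medskip
\noindent{\sc Separable sets:} Call $W\subset\R^{2n}$ {\it separable} if
$\phi^1_H(W)\cap(-W)=\emptyset$ for some $H\in\cH$. The next lemma adapts
the usual displacement argument for spectral numbers
(cf.\ \cite{Vit,EP-qmm}).

\begin{lemma}\label{lem-separable}
Let $W$ and $H$ be as above. If $F,G\in\cH$ are time-independent,
$\{F,G\}=0$ and $\supp G\subset W$, then
$|c(F+G)-c(F)|\leq2\sup|H|$.
\end{lemma}

\begin{proof}
Take smooth non-decreasing surjections
$\theta_1,\theta_2:[0,1]\to[0,1]$ whose derivatives are supported in
$(0,\frac12)$ and $(\frac12,1)$ respectively. Put
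\[
H^y_t=\theta_1'(t)(F+yG)+\theta_2'(t)H_{\theta_2(t)} .
\]
The starting point $z$ of an anti-periodic orbit satisfies
$\phi^1_H\phi^1_{F+yG}(z)=-z$. The flow of $F+yG$ preserves $G$. So if
$G(z)\neq0$, both $z$ and $\phi^1_{F+yG}(z)$ lie in $W$, which is
impossible. Thus $\partial_yH^y$ vanishes along the orbit, and
$c(H^0)=c(H^1)$ by Proposition~\ref{prop-c}(A).

By the same statement, scaling the second term of $H^y$ down to zero
changes $c$ by at most $\sup|H|$. Deforming $\theta_1'$ linearly to $1$
afterwards does not change $c$, because $F+yG$ is constant along orbits
and $\int_0^1(\theta_1'-1)\,dt=0$. Hence
$|c(H^y)-c(F+yG)|\leq\sup|H|$, and the lemma follows.
\end{proof}

\section{From anti-periodic orbits to quasi-states}\label{sec-fromto}

Call a symplectic covering $\pi:\R^{2n}\to M$ {\it admissible} if the
lift $g$ of a compatible metric on $M$ satisfies \eqref{eq-proper}. This
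does not depend on the metric. Fix such a covering. Smooth functions on
$M$ lift to $\cH$, and we write $c(F)$ for $c(F\circ\pi)$.

\medskip
\noindent{\sc Large sets:} Let $K\subset M$ be compact and $k\in\N$. A
{\it test function} for $K$ is a smooth $F$ with $F\geq-k$ on $M$ and
$F\geq k$ on $K$. Put
\[
h_k(K)=\inf\{c(F)\ :\ F\text{ is a test function for }K\}.
\]
Fix a non-principal ultrafilter $\cU$ on $\N$. We call $K$ {\it large} if
\[
\{k\in\N\ :\ h_k(K)\geq-C\}\in\cU\quad\text{for some }C>0 .
\]
A compact set containing a large set is large. The empty set is not
large, since $h_k(\emptyset)=-k$. The next proposition says that large
sets behave like the sets of full mass for a $\{0,1\}$-valued
quasi-measure in the sense of Aarnes \cite{Aar}.

\begin{prop}\label{prop-large}
Let $K,K'\subset M$ be compact.

\smallskip
\noindent (A) If $K\cup K'=M$, then $K$ or $K'$ is large.

\smallskip
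\noindent (B) If $K\cap K'=\emptyset$ and $K\cup K'$ is large, then $K$
or $K'$ is large.

\smallskip
\noindent (C) If $K$ and $K'$ are large, then $K\cap K'\neq\emptyset$.

\smallskip
\noindent (D) If $K$ is large and $\psi\in\Ham(M)$, then $\psi(K)$ is
large.
\end{prop}

\begin{proof}
Let $F,F'$ be test functions for $K,K'$.

(A) Here $F\geq-F'$, so $c(F)\geq-c(F')$ by \eqref{eq-mono} and oddness.
Thus $h_k(K)+h_k(K')\geq0$ for all $k$. One of the two terms is therefore
non-negative for a set of $k$ belonging to $\cU$.

(B) Take $[0,1]$-valued smooth functions $\chi,\chi'$ with disjoint
supports, equal to $1$ on $K$ and $K'$ respectively. Then
$\chi(F+k)+\chi'(F'+k)-k$ is a test function for $K\cup K'$. By
Proposition~\ref{prop-c}(C) and \eqref{eq-mono}, its spectral number is
at most $\max(c(F),c(F'))$. So
$h_k(K\cup K')\leq\max(h_k(K),h_k(K'))$, and we conclude as in (A).

(C) Suppose that $K$ and $K'$ are disjoint. There are $C>0$ and
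arbitrarily large $k$ with $h_k(K),h_k(K')\geq-C$. Fix a smooth $H$ on
$M$ equal to $2$ on $K$ and to $-2$ on $K'$. Fix a smooth non-decreasing
$f:\R\to[-1,1]$ with $f(\eta)=\eta$ for $|\eta|\leq\frac12$ and
$f(\eta)=\pm1$ for $\pm\eta\geq1$. Put
\[
F_y=kf(H-y),\qquad -1\leq y\leq1 .
\]
Then $F_y$ is a test function for $K$, and $-F_y$ is one for $K'$. By
oddness,
\begin{equation}\label{eq-tie}
|c(F_y)|\leq C\quad\text{for all }y\in[-1,1].
\end{equation}

Let $z\in\cO(F_y)$. Along $z$ the function $H-y$ has a constant value
$\eta$, and $z$ is also an anti-periodic orbit of $sH$, where
$s=kf'(\eta)\geq0$. We claim that $s>C+1$ if $k$ is large enough.
Otherwise $z$ has bounded length and lies in a fixed compact set, so
$|\int_z\lambda|\leq C_1$ with $C_1$ depending only on $C$ and $H$. Since
$c(F_y)=kf(\eta)-\int_z\lambda$, we get $k|f(\eta)|\leq C+C_1$. For large
$k$ this forces $|\eta|<\frac12$, and then $s=k>C+1$. The claim follows.

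Along $z$ we have $\partial_yF_y=-s$. Proposition~\ref{prop-c}(A) now
gives $c(F_{-1})-c(F_1)\geq2C+2$, which contradicts \eqref{eq-tie}.

(D) Let $\psi_y$ be the flow of a Hamiltonian $G_y$, with $\psi_1=\psi$,
and put $F_y=F\circ\psi_y^{-1}$. Then $\partial_yF_y=dG_y(\sgrad F_y)$.
The integral of this function along an orbit of $F_y$ is a difference of
two values of $G_y$. Hence $|c(F\circ\psi^{-1})-c(F)|\leq2\sup|G|$ for all
$F$, and so $|h_k(\psi(K))-h_k(K)|\leq2\sup|G|$ for all $k$.
\end{proof}

\noindent{\sc The functional:} Let $\Phi:M\to\R^d$ be continuous. Call a
closed set $A\subset\R^d$ {\it $\Phi$-large} if $\Phi^{-1}(A)$ is large.
A {\it center} of $\Phi$ is a point all of whose closed neighborhoods are
$\Phi$-large. By Proposition~\ref{prop-large}(C) there is at most one
center. If there are $\Phi$-large sets of arbitrarily small diameter, then
a center exists: these sets meet the compact set $\Phi(M)$, so a
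subsequence of them converges to a point.

Every $F\in C(M)$ has a center. Indeed, cut $\R$ into consecutive closed
intervals of length $\epsilon$. By Proposition~\ref{prop-large}(A), the
union of the even ones or the union of the odd ones is $F$-large. By
Proposition~\ref{prop-large}(B), so is a single interval. We define
\[
\zeta(F)=\text{the center of }F .
\]
Directly from the definition, if $\Phi$ has center $b$, then
\begin{equation}\label{eq-center}
\zeta(f\circ\Phi)=f(b)\quad\text{for every continuous }f:\R^d\to\R .
\end{equation}
In particular $\zeta$ is normalized and dispersion-free.

Let $F\leq G$ and $\epsilon>0$. The large sets
$\{F\geq\zeta(F)-\epsilon\}$ and $\{G\leq\zeta(G)+\epsilon\}$ have a
common point, so $\zeta(F)\leq\zeta(G)+2\epsilon$. Thus $\zeta$ is
monotone. It is $\Ham(M)$-invariant by Proposition~\ref{prop-large}(D).
If $\zeta(F)\neq0$, then $\supp F$ is large, and hence is not displaceable
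by parts (C) and (D). So $\zeta$ has the vanishing property.

\medskip
\noindent{\sc A criterion for quasi-linearity:} A smooth map
$\Phi:M\to\R^2$ is {\it involutive} if its components Poisson commute.
Call $b\in\R^2$ {\it negligible} for $\Phi$ if there are an open
neighborhood $U$ of $b$ and a constant $C$ such that
\begin{equation}\label{eq-negligible}
|c((f+f_1)\circ\Phi)-c(f\circ\Phi)|\leq C
\quad\text{for all }f\in C^\infty(\R^2),\ f_1\in C_c^\infty(U).
\end{equation}
Negligible points form an open set which contains
$\R^2\setminus\Phi(M)$.

\begin{thm}\label{thm-criterion}
Assume that $M$ has an admissible covering for which every involutive map
$M\to\R^2$ has a dense set of negligible points. Then $\zeta$ is a
symplectic quasi-state, and both conclusions of Theorem~\ref{thm-main}
hold for $M$.
\end{thm}

\begin{proof}
By \eqref{eq-center}, quasi-linearity will follow once every involutive
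$\Phi$ is shown to have a center.

Let $U$ satisfy \eqref{eq-negligible}, let $B\subset U$ be compact and let
$A\subset\R^2$ be closed. We claim that
\begin{equation}\label{eq-remove}
A\cup B\text{ is $\Phi$-large}\ \Longrightarrow\ A\text{ is $\Phi$-large}.
\end{equation}
Take a test function $F$ for $\Phi^{-1}(A)$. The compact set
$\Phi(\{F\leq k-1\})$ misses $A$. Choose a smooth $f:\R^2\to[-k,k]$ equal
to $-k$ on this set and to $k$ on $A$. Then $f\circ\Phi\leq F+1$. Choose
$f_1\geq0$ in $C_c^\infty(U)$ equal to $2k$ on $B$. Then
$(f+f_1)\circ\Phi$ is a test function for $\Phi^{-1}(A\cup B)$, with
spectral number at most $c(F)+1+C$. Thus
$h_k(\Phi^{-1}(A\cup B))\leq h_k(\Phi^{-1}(A))+1+C$, which proves
\eqref{eq-remove}.

Given $\epsilon>0$, place a square grid of mesh $\epsilon$ in $\R^2$ so
that all its vertices are negligible; a generic translate will do. Only
finitely many cells meet $\Phi(M)$. For small $\delta>0$ let $A_1$ be the
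closed $\delta$-neighborhood of the grid lines, and let $A_2$ be the
closure of its complement. One of these two sets is $\Phi$-large by
Proposition~\ref{prop-large}(A).

The set $A_2$ is a disjoint union of closed squares. The set $A_1$ is the
union of the closed squares of side $4\delta$ centered at the vertices
and of pairwise disjoint closed rectangles, one along each edge. If $A_1$
is $\Phi$-large and $\delta$ is small enough, \eqref{eq-remove} lets us
discard the vertex squares that meet $\Phi(M)$, one at a time. So the
union of the rectangles is $\Phi$-large. In both cases
Proposition~\ref{prop-large}(B) yields a $\Phi$-large set of diameter at
most $2\epsilon$. Hence $\Phi$ has a center.

It remains to obtain the invariance property. The $\Ham(M)$-invariant
symplectic quasi-states with the vanishing property form a convex set.
This set is compact in the topology of pointwise convergence, and it
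contains $\zeta$. The group $\Symp_0(M)/\Ham(M)$ acts on it by continuous
affine maps and is abelian \cite{Ban}. The Markov--Kakutani theorem
provides a fixed point.
\end{proof}

\section{Quasi-linearity in dimension four}\label{sec-four}

We prove Theorem~\ref{thm-main} by checking the assumption of
Theorem~\ref{thm-criterion} in each case.

\subsection{A recipe for finding negligible points}\label{subsec-recipe}

Let $\pi:\R^4\to M$ be an admissible covering. Its deck group $\Gamma$ is
torsion-free, since $M$ is aspherical. Let $\Phi:M\to\R^2$ be involutive.
By Sard's theorem it suffices to find a negligible point in every closed
disc $D\subset\Phi(M)$ of regular values. By the Arnold--Liouville
theorem, $\Phi^{-1}(D)$ is a finite disjoint union of copies of
$\T^2\times D$, fibered over $D$ by Lagrangian tori.

Let $\cV$ be the set of connected components of
$(\Phi\circ\pi)^{-1}(D)$. It is a locally finite collection consisting of
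finitely many $\Gamma$-orbits. The stabilizer $\Gamma_V$ of $V\in\cV$ is
an image of $\pi_1(\T^2)$, so it is free abelian of rank at most $2$. It
acts cocompactly on $V$. Put
\[
\cV_0=\{V\in\cV\ :\ V\cap(-V)\neq\emptyset\}.
\]
For $U\subset D$, write $V|_U$ for the part of $V$ lying over $U$.

\begin{lemma}\label{lem-recipe}
Let $U\subset D$ be an open disc. Suppose that $\cV_0$ is divided into
finitely many classes, and that for each class the union of the sets
$V|_U$ is separable. Then every point of $U$ is negligible.
\end{lemma}

\begin{proof}
Let $f,f_1$ be as in \eqref{eq-negligible} and let
$F=f\circ\Phi\circ\pi$. Write $f_1\circ\Phi\circ\pi=G_0+G_1+\dots+G_m$.
Here $G_0$ is supported on the components outside $\cV_0$, and $G_i$,
$i\geq1$, on the components of the $i$-th class. All these functions lie
in $\cH$ and are locally functions of $\Phi\circ\pi$. So they commute with
$F$ and with each other, and their flows, like that of $F$, preserve each
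$V$.

An anti-periodic orbit of $F+yG_0$ therefore meets no component outside
$\cV_0$. Hence $c(F+G_0)=c(F)$ by Proposition~\ref{prop-c}(A). Now add
$G_1,\dots,G_m$ one by one and apply Lemma~\ref{lem-separable}.
\end{proof}

\begin{lemma}\label{lem-finite}
Suppose that $(\R^4,g)$ is a symmetric space of non-positive curvature and
that $z\mapsto-z$ is its geodesic symmetry at $0$. Then $\cV_0$ is finite.
\end{lemma}

\begin{proof}
By the flat torus theorem \cite[Theorem II.7.1]{BH}, a free abelian
subgroup of $\Gamma$ of rank $r$ preserves an $r$-dimensional flat and
acts on it cocompactly. So each $V$ is at Hausdorff distance at most
$\rho$ from a flat $P_V$. One $\rho$ serves all $V$, because there are
finitely many orbits. If $z,-z\in V$, convexity of the distance to $P_V$
shows that their midpoint $0$ is within $\rho$ of $P_V$. Then $V$ meets
the closed ball of radius $2\rho$ about $0$, and only finitely many $V$
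do so.
\end{proof}

Call $Y\subset\R^{2m}$ {\it one-sided} if there are a linear function
$\ell$ and a constant $C>0$ with $\ell(z)\geq|z|-C$ on $Y$, where $|z|$ is
the Euclidean norm. Bounded sets are one-sided.

\begin{lemma}\label{lem-one-sided}
If $Y$ is one-sided, then $\phi^1_H(Y)\cap(-Y)=\emptyset$ for some
compactly supported Hamiltonian $H$ on $\R^{2m}$.
\end{lemma}

\begin{proof}
On $-Y$ we have $\ell\leq C$. Choose $v$ with $\ell(v)>2C$. Put
$H(z)=\chi(z/r)\,\omega(z,v)$, where $\chi$ has compact support and equals
$1$ on the ball of radius $2$. The speed of the flow is bounded
independently of $r$. Let $r$ be large. A point of $Y$ with $|z|\leq r$ is
translated by $v$. A point of $Y$ with $|z|>r$ has $\ell(z)>r-C$ and moves
a bounded distance. Both end up in $\{\ell>C\}$.
\end{proof}

\subsection{The case of the four-torus}\label{subsec-torus}

Fix $x\in\T^4$ and put $\pi(z)=x+z$. This covering is admissible, and
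$\cV_0$ is finite by Lemma~\ref{lem-finite}. In view of
Lemma~\ref{lem-recipe}, with each class a single component, it suffices
to prove the following.

\begin{prop}\label{prop-torus}
Let $V\in\cV$. All but finitely many interior points $b$ of $D$ have a
neighborhood $U$ such that $V|_U$ is separable.
\end{prop}

We use a theorem of Dimitroglou Rizell, Goodman and Ivrii
\cite[Theorem B]{DGI}: {\it every closed exact Lagrangian submanifold of
$T^*\T^2$ is Hamiltonian isotopic to the zero section.} After a cut-off,
the isotopy is compactly supported.

\begin{proof}
{\sc Case I: $\Gamma_V$ has rank at most $1$.} Split $\R^4$ into
$\omega$-orthogonal symplectic planes $E_1\oplus E_2$ with
$\Gamma_V\subset E_1$. The projection of $V$ to $E_2$ is bounded. Apply
Lemma~\ref{lem-one-sided} in $E_2$ and pull the Hamiltonian back to
$\R^4$. The pull-back lies in $\cH$, so $V$ is separable.

\medskip
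\noindent{\sc Case II: $\Gamma_V$ has rank $2$.} The quotient
$V/\Gamma_V\subset\R^4/\Gamma_V$ is fibered by embedded Lagrangian tori
$L_b$, $b\in D$. Each inclusion $L_b\subset\R^4/\Gamma_V$ induces an
isomorphism on $\pi_1$. Since $\int_{L_b}\omega=0$, the lattice $\Gamma_V$
spans a Lagrangian plane. Choose linear coordinates $(q,p)$ on $\R^4$ with
$\omega=dp\wedge dq$ and $\Gamma_V=\Z^2\times\{0\}$. Then
$\R^4/\Gamma_V=T^*\T^2$, and $z\mapsto-z$ descends to the
symplectomorphism $R(q,p)=(-q,-p)$.

Define $I(b)\in\R^2$ by requiring $(p-I(b))\,dq$ to be exact on $L_b$.
These are the action coordinates of the fibration, so $I$ is a local
diffeomorphism and has finitely many zeros in $D$. Let $I(b)\neq0$. The
translate of $L_b$ by $(0,-I(b))$ is exact. By the theorem just quoted, a
compactly supported Hamiltonian diffeomorphism $\psi$ takes $L_b$ to
$\{p=I(b)\}$. Then $\psi'=R\psi R$ takes $R(L_b)$ to the disjoint torus
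$\{p=-I(b)\}$.

Hence $(\psi')^{-1}\psi$ moves $L_b$ off $R(L_b)$. By compactness it also
moves some neighborhood of $L_b$ off the image of that neighborhood under
$R$. It is generated by a compactly supported Hamiltonian on $T^*\T^2$,
whose lift to $\R^4$ lies in $\cH$. So $V|_U$ is separable for a small
neighborhood $U$ of $b$.
\end{proof}

This proves Theorem~\ref{thm-main} in case (A).

\begin{rem}\label{rem-points}
{\rm Denote the resulting dispersion-free quasi-state by $\zeta_x$. For
every continuous homomorphism $\ell:\T^4\to\R/\Z$ and every continuous
function $f$ on $\R/\Z$,
\[
\zeta_x(f\circ\ell)=f(\ell(x)).
\]
Indeed, for smooth $f$ the anti-periodic orbits of $f\circ\ell\circ\pi$
are straight segments through $0$, on which $\lambda$ vanishes. So
$c(f\circ\ell)=f(\ell(x))$. It follows that $h_k(\ell^{-1}(A))=-k$ for
every closed $A$ not containing $\ell(x)$. Such sets $\ell^{-1}(A)$ are
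not large, which gives the formula. In particular the quasi-states
$\zeta_x$, $x\in\T^4$, are pairwise distinct.}
\end{rem}

\subsection{The case of a locally symmetric K\"ahler surface}
\label{subsec-symmetric}

If the universal cover is $\C^2$, then by Bieberbach's theorem $\pi$
factors through a torus that finitely covers $M$. Negligibility depends
only on $\Phi\circ\pi$, so Section~\ref{subsec-torus} applies.

Otherwise the universal cover is $Z\times Z'$, where $Z$ is $\HH$ or the
complex hyperbolic plane, and $Z'$ is $\C$, $\HH$ or a point. Given
$x\in Z$, take the unit ball model of $Z$ centered at $x$. For a suitable
$a>0$, the {\it radial chart}
\[
w\mapsto\frac{a\,w}{\sqrt{1-|w|^2}}
\]
is a symplectomorphism from $Z$ onto the standard $\R^{2m}$, $m=1$ or $2$.
Indeed, it pulls $\lambda$ back to $a^2\lambda/(1-|w|^2)$, a primitive of
the K\"ahler form. It takes geodesics through $x$ to lines through $0$,
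and the geodesic symmetry at $x$ to $z\mapsto-z$.

\begin{lemma}\label{lem-geodesic}
Let $\gamma\subset Z$ be a complete geodesic that misses $x$. For every
$\rho$, the $\rho$-neighborhood of $\gamma$ is one-sided in the radial
chart.
\end{lemma}

\begin{proof}
The neighborhood accumulates on the unit sphere only at the end-points
$e_\pm$ of $\gamma$. A geodesic in $Z$ is determined by its end-points, so
$e_+\neq-e_-$. The linear function $\langle e_++e_-,\cdot\rangle$ is
therefore positive at both $e_+$ and $e_-$. A large multiple of it serves
as $\ell$.
\end{proof}

For each free abelian subgroup $A\subset\Gamma$ of rank at most $2$,
choose an $A$-invariant flat in $Z\times Z'$. It lies in a maximal flat,
and maximal flats of a product are products. So its projection to $Z$ lies
in a geodesic $\gamma_A$. There are countably many $A$, and we choose
$x\in Z$ outside all the $\gamma_A$.

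Identify $Z\times Z'$ with $\R^4$ using the radial chart at $x$ on $Z$,
and a radial or linear chart on $Z'$. The resulting covering is
admissible, since $\dist_g(z,-z)=2\dist_g(z,0)$. By Lemma~\ref{lem-finite}
the set $\cV_0$ is finite. Each $V$ projects to $Z$ within a bounded
distance of $\gamma_{\Gamma_V}$. By Lemmas~\ref{lem-geodesic} and
\ref{lem-one-sided}, a compactly supported Hamiltonian on $Z$ moves this
projection off its negative. The pull-back of that Hamiltonian lies in
$\cH$, so $V$ is separable. Lemma~\ref{lem-recipe} completes case (B).

\subsection{The case of a surface bundle}\label{subsec-bundle}

Let $M\to\Sigma$ be a bundle as in (C). Put a hyperbolic metric on
$\Sigma$. Choose $x\in\HH$ lying on no axis of a non-trivial element of
$\pi_1(\Sigma)$, and identify $\HH$ with $\R^2$ by the radial chart at
$x$. Let $M'\to\HH$ be the pulled back bundle, and let $(\Sigma',\sigma)$
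be its fiber over $x$.

\medskip
\noindent{\sc Global Darboux coordinates:} The $\omega$-orthogonal
complements of the fibers form a connection. On its horizontal planes
$\omega$ equals $\nu$ times the area form of the base. Here $\nu$ is a
smooth function on $M$, which is positive if $\Sigma$ is suitably
oriented. Parallel transport along rays from $x$ identifies $M'$ with
$\R^2\times\Sigma'$, with coordinates $(w,\xi)$.

The Euler vector field of $\R^2$ is horizontal in these coordinates, so its
contraction with $\omega$ is $2\nu\lambda$. The homotopy formula gives
\[
\omega=\sigma+d(u\lambda),\qquad u(w,\xi)=\int_0^12s\,\nu(sw,\xi)\,ds .
\]
Note that $\min\nu\leq u\leq\max\nu$, and that $u|w|^2$ strictly increases
along each ray. So the map $(w,\xi)\mapsto(\sqrt u\,w,\xi)$ is bijective.
It pulls $d\lambda+\sigma$ back to $\omega$, hence it is a
symplectomorphism from $M'$ to the symplectic product
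$\R^2\times\Sigma'$.

By Moser's theorem, $\sigma$ is the area form of a metric of constant
non-positive curvature. Identify the universal cover of $\Sigma'$ with
$\R^2$ by a radial or linear chart. We obtain a symplectic covering
$\pi:\R^2\times\R^2\to M$, and we write $z=(z_1,z_2)$. Let
$P:\R^4\to\HH$ be the lifted bundle projection. It is Lipschitz and
equivariant, and we have two further properties.

\begin{itemize}
\item[(i)] $P(z)$ is a multiple of $z_1$, with a positive factor bounded
away from $0$ and $\infty$. In particular $x$ lies on the geodesic segment
from $P(z)$ to $P(-z)$.
\item[(ii)] Over a bounded set of values of $z_1$, the metric $g$ is
uniformly equivalent to the product of the constant curvature metrics.
Indeed, both are invariant under the cocompact action of
$\pi_1(\Sigma')$ on the second factor.
\end{itemize}

Suppose that $\dist_g(z,-z)\leq s$. By (i), $z_1$ is bounded in terms of
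$s$, and it stays bounded along a shortest path from $z$ to $-z$. By (ii),
the distance from $z_2$ to $-z_2$ is then bounded too. Thus $\pi$ is
admissible. Property (ii) also shows that compactly supported Hamiltonians
of the variable $z_1$ belong to $\cH$.

\medskip
\noindent{\sc Negligible points:} The image of $\Gamma_V$ in
$\pi_1(\Sigma)$ is abelian, hence trivial or infinite cyclic. So $P(V)$
lies within distance $\rho$ of a set $\gamma_V$, which is a point or an
axis respectively. We choose the $\gamma_V$ equivariantly. Then $\rho$ can
be taken independent of $V$. The sets $\gamma_V$ form finitely many
$\pi_1(\Sigma)$-orbits, and hence a locally finite collection.

If $V\in\cV_0$, property (i) and convexity give
$\dist(x,\gamma_V)\leq\rho$. So $\gamma_V$ takes finitely many values on
$\cV_0$, and we divide $\cV_0$ into classes accordingly. By
Lemma~\ref{lem-geodesic} and (i), the union of each class has one-sided
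projection to the $z_1$-plane. It is separable by
Lemma~\ref{lem-one-sided}, and Lemma~\ref{lem-recipe} applies.

\medskip
Theorem~\ref{thm-main} is now proved in all cases.\qed

\section{Tori without Calabi quasi-morphisms}\label{sec-no-qm}

Let $\omega$ be as in Theorem~\ref{thm-no-qm}. Integral covectors
$\ell_1,\ell_2$ define circle-valued functions on $\T^{2n}$. Their Poisson
bracket is the constant $\Pi(\ell_1,\ell_2)$, where $\Pi$ is the Poisson
bivector.

\begin{lemma}\label{lem-small}
The form $\Pi$ takes arbitrarily small positive values on pairs of
integral covectors.
\end{lemma}

\begin{proof}
Otherwise, for every integral $\ell$ the values of $\Pi(\ell,\cdot)$ on
integral covectors form a cyclic group. Write $\Pi=\sum a_i\Pi_i$, with
non-zero rational $\Pi_i$ and with $a_i\in\R$ linearly independent over
$\Q$. Then for every integral $\ell$ the vectors $\Pi_i\ell$ lie on one
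line, so $\Pi_1\ell\wedge\Pi\ell=0$. This polynomial identity extends to
all real $\ell$. Every non-zero $\ell$ is thus an eigenvector of
$\Pi^{-1}\Pi_1$, and $\Pi$ is a multiple of $\Pi_1$. Hence $\omega$ is a
multiple of an integral form, contrary to the assumption.
\end{proof}

\noindent{\sc Proof of Theorem~\ref{thm-no-qm}.} Equip $\T^2=\R^2/\Z^2$
with the area form for which the coordinates have bracket $1$. Fix a
function $F$ on $\T^2$ of mean value $1$, supported in a displaceable open
disc $U$. The group $\tHam(\T^2)$ is perfect \cite{Ban}, so $\phi_F$ is a
product of some number $m$ of commutators.

Take integral $\ell_1,\ell_2$ with $\epsilon=\Pi(\ell_1,\ell_2)>0$. They
define a surjective homomorphism $\ell=(\ell_1,\ell_2):\T^{2n}\to\T^2$.
Its differential maps the plane spanned by $\sgrad\ell_1$ and
$\sgrad\ell_2$ isomorphically onto $\R^2$. Denote the inverse by $\iota$.
For a Hamiltonian $H$ on $\T^2$ put $\widehat H=\epsilon^{-1}H\circ\ell$.
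Then $\sgrad\widehat H=\iota(\sgrad H)$, and therefore
\[
\phi^t_{\widehat H}(z)=z+\iota\big(\delta_t(\ell(z))\big),
\]
where $\delta_t(a)\in\R^2$ is the displacement of $a$ under the lift of
$\phi^t_H$ to $\R^2$. This formula respects composition and homotopies with
fixed end-points. So $\phi_H\mapsto\phi_{\widehat H}$ is a homomorphism
$\tHam(\T^2)\to\tHam(\T^{2n})$. Since $\phi^t_{\widehat H}$ covers
$\phi^t_H$, the set $\ell^{-1}(U)$ is displaceable.

Suppose that $\mu$ is a Calabi quasi-morphism on $\tHam(\T^{2n})$ with
defect $C$. The map $\ell$ preserves normalized Haar measure, so
\[
\mu(\phi_{\widehat F})=\epsilon^{-1}\int_{\T^{2n}}\omega^n .
\]
On the other hand, $\phi_{\widehat F}$ is a product of $m$ commutators. A
homogeneous quasi-morphism is conjugation invariant, so $|\mu|\leq C$ on
commutators, and $|\mu(\phi_{\widehat F})|\leq2mC$. Neither $m$ nor $C$
depends on $\epsilon$, which can be made arbitrarily small by
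Lemma~\ref{lem-small}. This is a contradiction.\qed

\end{document}
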